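# The optimal residual energy of nonequilibrium Monte Carlo in random k-SAT beyond the rigidity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonequilibrium Monte Carlo has been reported to leave fewer violated clauses than survey propagation and parallel tempering on random 4-SAT just past the rigidity threshold. We determine, for large $k$, how low fast solvers of this kind can go. At clause density $\kappa2^k\ln k/k$ with $\kappa\ge1$, one zero-temperature sweep violates a fraction $2^{-k}[(1-\kappa^{-1/2})^2+o_k(1)]$ of the clauses. At the rigidity threshold, its guarantee improves on that of the best known sampler by a factor of order $\ln k/(\ln\ln k)^2$. We then prove that no stable algorithm beats the curve $(1-\kappa^{-1/2})^2$. The bound applies to annealing, tempering, message passing and nonequilibrium Monte Carlo run for logarithmically many sweeps. The same method shows that low-degree polynomials cannot find solutions for any $\kappa>1$. This lowers the previous constant $4.911$ to the optimal value $1$, as Bresler and Huang conjectured.

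---

Random $k$-SAT is a standard test of the idea that the geometry of a glassy landscape controls what solvers can do. As the number $\alpha$ of clauses per variable grows, typical solutions first develop long-range correlations (reconstruction) and then acquire frozen variables (rigidity). Past these transitions, a solver is judged by the number of clauses it leaves violated.

Mohseni et al. [1] introduced Nonequilibrium Monte Carlo (NMC), which detects rigid variables and heats them selectively. On random 4-SAT with 5000 variables, just past the rigidity threshold, it typically left fewer violations than survey propagation and adaptive parallel tempering. A learned variant followed [2]. These comparisons are numerical. They leave open what residual energy can be guaranteed, and whether another solver could do better.

Rigorous results are available for large $k$. Coja-Oghlan's algorithm finds solutions up to $(1-o_k(1))2^k\ln k/k$ [3]. On the finer scale $\alpha=(2^k/k)(\ln k+\ln\ln k+c)$, Wang, Yin, Yu and Zhang located reconstruction at $c=\gamma_*+o_k(1)$, with $\gamma_*\approx0.871$, and rigidity at $c=1+o_k(1)$ [4]. Galanis, Štefankovič and Zhang sample solutions in polynomial time below reconstruction [5]; see also [6]. At higher densities, the best guarantee we can extract from these works comes from solving as many clauses as they allow and ignoring the rest.

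On the negative side, Bresler and Huang ruled out local and low-degree algorithms above $4.911\cdot2^k\ln k/k$, and conjectured that the correct constant is $1$ [7]. Huang and Sellke strengthened the probability bound at the same constant [8]. Residual energies have mainly been studied in a different limit, $\alpha\to\infty$ at fixed $k$ [9, 10].

Here we determine the optimal residual energy of stable algorithms at $\alpha=\kappa2^k\ln k/k$, to leading order in $k$, for every $\kappa\ge1$. Relative to the energy of a random assignment, it is

$$h_*(\kappa)=\left(1-\kappa^{-1/2}\right)^2. \tag{1}$$

The lower bound belongs to the overlap-gap method [11, 12]. We select assignments successively along a path of instances, as in [7, 13], and we use trees of correlated instances, as in [14]. There are two new steps. First, assignments are selected in small, well-separated groups, within which only a variable flipped for the first time carries appreciable entropy. Second, undoing those flips turns any algorithm below (1) into a better one. Repeating this produces a negative energy.

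All results are proofs for sufficiently large $k$. We report no simulations and make no claim about $k=4$.

## I. A nonequilibrium sweep and its limits

An assignment is a vector $x\in\{\pm1\}^N$. A clause is a pair $(I,s)$ with $I\in[N]^k$ and $s\in\{\pm1\}^k$. Its $r$-th literal is true when $x_{I_r}\ne s_r$, so $x$ violates it exactly when $x_I=s$. A random formula $\Phi$ consists of $m=\alpha N$ independent uniform clauses; we ignore integer rounding. Let $H(\Phi,x)$ count the violated clauses, and set

$$\ell=\ln k,\qquad \lambda=\frac{k\alpha}{2^k}=\kappa\ell,\qquad u=\frac Nk,\qquad h=\frac{H}{\lambda u}.$$

A random assignment has $h\approx1$. Let $d(x,y)$ be the Hamming distance divided by $u$. For uniform $I$,

$$\Pr(x_I=y_I)=\left(1-d(x,y)/k\right)^k\le e^{-d(x,y)}. \tag{2}$$

We send $N\to\infty$ first. The symbol $o(1)$ and the phrase "with high probability" (w.h.p.) refer to this limit. Terms $o_k(1)$ vanish when $k\to\infty$ afterwards.

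We begin with a heuristic account of (1). At energy $h$, flipping a variable repairs about $\mathrm{Poisson}(\lambda h)$ clauses and breaks about $\mathrm{Poisson}(\lambda)$ clauses. The flip is downhill with probability roughly $e^{-\lambda(1-\sqrt h)^2}$. Of order $N/k$ flips suffice to renew these counts. Descent can therefore continue while one variable in $k$ is downhill, which means until $\lambda(1-\sqrt h)^2=\ln k$. The simplest nonequilibrium dynamics already reaches this point.

> **Algorithm 1: zero-temperature sweep.**
> Start from $x=(+1,\dots,+1)$.
> For $i=1,\dots,N$, flip $x_i$ if this strictly lowers $H$.

**Theorem 1.** *Fix $K\ge1$. For sufficiently large $k$ and $\ell\le\lambda\le K\ell$, Algorithm 1 w.h.p. returns an assignment with*

$$h\le\left(1+\frac7\ell\right)\left(1-\sqrt{\frac{\ell-5\ln\ell}{\lambda}}\right)^2=h_*(\kappa)+o_k(1).$$

For a deterministic algorithm $A$, let $S$ be the number of output coordinates that change when one uniformly chosen clause of $\Phi$ is redrawn. Call $A$ *stable* if $\mathbb E S^2=o(N)$. Its running time is unrestricted.

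**Theorem 2.** *Fix $\kappa>1$ and $a<h_*(\kappa)$. For sufficiently large $k$, every stable algorithm satisfies*

$$\liminf_{N\to\infty}\mathbb E\,h(\Phi,A(\Phi))\ge a.$$

Section VI applies this theorem to Monte Carlo solvers. For exact solutions we can also treat low-degree polynomials, which need not be stable in this sense. As in [7], the input is encoded by indicators of its literals, and the coefficients may be random but are independent of $\Phi$.

**Theorem 3.** *For every $\kappa>1$ there are $a,\zeta>0$ such that the following holds for sufficiently large $k$. Let $P(\Phi)\in\mathbb R^N$ be a polynomial of degree at most $D$ with $\mathbb E\|P\|^2\le\Gamma N$, where $\Gamma,D\ge1$ and $\Gamma D=o(N)$. Say that $P$ succeeds if some $x$ with $h(\Phi,x)\le a$ satisfies $x_iP_i(\Phi)\ge1$ for all but $\zeta N/k$ indices. Then $P$ succeeds with probability $o(1)$.*

This proves the low-degree statement in Conjecture 2.7 of [7]. The constant $1$ is optimal, since [7] constructs successful polynomials for every $\kappa<1$.

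## II. Energy reached by one sweep

We prove Theorem 1 by deferred decisions, in the spirit of [3]. Put

$$b=1-\sqrt{(\ell-5\ln\ell)/\lambda},\qquad h_0=(1+7/\ell)b^2.$$

For large $k$ we have $\lambda b\ge1$. The energy never increases, so it suffices to reach $h_0$ within the first $N/\ell$ steps.

Before step $i$, reveal all sign vectors and all entries of the tuples $I$ that are smaller than $i$. This information determines the previous updates and the current truth value of every literal. Given it, the hidden entries are independent and uniform on $\{i,\dots,N\}$. We claim that w.h.p. the following hold for every $i\le N/\ell$.

- **(a)** At most $2e^{-k/\ell}\lambda u$ violated clauses have more than $6k/\ell$ revealed entries.
- **(b)** At most $(1+1/k)\lambda(N-i+1)$ clauses have exactly one true literal and have it at a hidden entry.

A clause counted in (a) has $r>6k/\ell$ entries in $[1,N/\ell]$ and has sign $+1$ at all other entries. With $r\sim\mathrm{Bin}(k,1/\ell)$, this has probability

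$$2^{-k}\,\mathbb E\left[2^r\mathbf 1\{r>6k/\ell\}\right]\le2^{-k}2^{-6k/\ell}\,\mathbb E4^r\le2^{-k}e^{-k/\ell}.$$

The law of large numbers gives (a).

For (b), call a clause *idle* if some entry at least $i$ carries the sign $-1$. Idle clauses do not affect the first $i-1$ updates. Condition on which clauses are idle and on the values of the others. This fixes the current assignment and leaves the idle clauses independent. For that assignment, a uniform clause is counted in (b) with probability $k2^{-k}(N-i+1)/N$, and every counted clause is idle. A uniform clause is idle with probability at least $1-(3/4)^k$. A Chernoff bound and a union bound over $i$ give (b).

Suppose that (a) and (b) hold at step $i$ and that $h>h_0$. The violated clauses then contain at least

$$(h_0-2e^{-k/\ell})(1-6/\ell)\lambda N\ge b^2\lambda N$$

hidden entries. Let $X$ count those equal to $i$, and let $Y$ count the true literals in (b) whose entry equals $i$. Given the revealed information, $X$ and $Y$ are independent binomials. Unless $i$ occurs twice in a clause, which has probability $O(1/N)$, flipping $x_i$ changes $H$ by $Y-X$. Hence the conditional probability of a flip is at least $p-o(1)$, where

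$$p=\Pr\left[\mathrm{Poisson}(\lambda b^2)>\mathrm{Poisson}(\lambda+\lambda/k)\right].$$

Let $z=\lambda b$, $j=\lfloor z\rfloor$ and $\pi_n=e^{-z}z^n/n!$. At least half of the mass of $\pi$ lies below $2z$, and $j$ is its mode. Thus $\pi_j\ge1/(6z)$ and $\pi_{j+1}\ge\pi_j/2$. Keeping only the outcome $(j+1,j)$ gives, for large $k$,

$$p\ge b\,e^{-\lambda(1-b)^2-\lambda/k}\,\pi_j\pi_{j+1}\ge\frac{\ell^5}{100\lambda^2k}\ge\frac{4\lambda\ell}{k}.$$

By Azuma's inequality, w.h.p. either $h$ reaches $h_0$ within $N/\ell$ steps or at least $3\lambda u$ flips occur. The second alternative is impossible, because $H$ starts at $(1+o(1))\lambda u$ w.h.p. and every flip lowers it. ∎

## III. Entropy and energy of fresh variables

Both lower bounds use the same arrangement of assignments. Fix $0<\varepsilon\le1/2$, independent of $k$, and put

$$M=\lceil\ell^4\rceil,\qquad R=(\ln\ell)^2.$$

A *group* is a sequence of assignments $x^0,\dots,x^M$. Let $T_c$ be the set of coordinates on which at least one of $x^0,\dots,x^c$ differs from $x^0$. The *fresh variables* of step $c\ge1$ are $F_c=T_c\setminus T_{c-1}$, and $\phi_c=|F_c|/u$. Let $y^c$ be $x^c$ with its fresh variables reset to their values in $x^0$.

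A list of $k$ groups is *admissible* if:

1. For every $c\ge1$, $\phi_c\le\varepsilon+\varepsilon^2$, and $x^c$ is within distance $3R$ of an earlier member of its group.
2. In each group after the first, $x^0$ is within distance $2\ell^2$ of a member of an earlier group.

Each group may also carry one extra assignment, its *anchor*, within distance $3R$ of its $x^0$.

**Lemma 1.** *There are at most $\exp[kMu\ell(\varepsilon+\varepsilon^2+o_k(1))]$ admissible lists.*

*Proof.* For $0<r\le n$, an $n$-element set has at most $(en/r)^r$ subsets of size at most $r$. To specify $x^c$, give $F_c$, the index $b<c$ of a nearby member, and the coordinates of $T_{c-1}$ where $x^c$ and $x^b$ differ. Since $|T_{c-1}|\le Mu$, the logarithm of the number of choices is at most

$$(\varepsilon+\varepsilon^2)u\ln(ek/\varepsilon)+\ln M+3Ru\ln(eM)=u\ell(\varepsilon+\varepsilon^2+o_k(1)).$$

The first $x^0$ contributes $ku\ln2$. Every other $x^0$, and every anchor, contributes $O(u\ell^3)$. These terms sum to $o_k(1)\,kMu\ell$. ∎

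Next, label each step of a group as *short* or *long*. Fix $\theta>0$, put $\psi=(\varepsilon+2\varepsilon^2)(e^\theta-1)$, and define

$$f_c(I,s)=\begin{cases}(\theta-\psi)\mathbf 1\{y^c_I=s\}-\theta\,\mathbf 1\{x^c_I=s\},&c\text{ short},\\ -\theta\,\mathbf 1\{x^c_I=s\},&c\text{ long}.\end{cases} \tag{3}$$

**Lemma 2.** *Take a group in an admissible list and a set $B\subseteq\{1,\dots,M\}$, and let $f=\sum_{c\in B}f_c$. For large $k$,*

$$\mathbb E_I\sum_s\left(e^{f(I,s)}-1\right)\le-(1-e^{-\theta})\sum_{c\in B}\nu_c.$$

*Here $\nu_c=1-e^{-\phi_c}$ for a short step, while for a long step*

$$\nu_c=1-\sum_{b\in B,\,b<c}\left(e^{-d(x^c,x^b)}+e^{-d(x^c,y^b)}\right).$$

*Proof.* Add the terms $f_c$ in increasing order, and write $f_{<c}$ for the sum before step $c$. We bound each increment of $\sum_s(e^f-1)$.

Let $c$ be short. Condition on the positions and values of the entries of $I$ that lie in $T_{c-1}$. The assignments $y^c$, $x^b$ and $y^b$ with $b<c$ all agree with $x^0$ outside $T_{c-1}$. The conditioning therefore determines which of their restrictions to $I$ coincide, and hence determines $w=\exp f_{<c}(I,y^c_I)$.

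Let $\chi$ indicate that $I$ meets $F_c$. If $\chi=0$, then $x^c_I=y^c_I$. If $\chi=1$, then $x^c_I$ differs from $y^c_I$ and from all earlier restrictions. In both cases the increment equals

$$w\left(e^{\theta\chi-\psi}-1\right)-(1-e^{-\theta})\chi.$$

The conditional probability that $\chi=1$ is at most $k|F_c|/(N-Mu)\le\varepsilon+2\varepsilon^2$. The conditional mean of $e^{\theta\chi}$ is thus at most $1+\psi\le e^\psi$, so the first term has nonpositive mean. Also $\mathbb E\chi\ge1-e^{-\phi_c}$.

If $c$ is long, the increment is $-(1-e^{-\theta})\exp f_{<c}(I,x^c_I)$. The exponential is positive, and it equals $1$ unless $x^c_I$ coincides with an earlier restriction indexed by $B$. Apply (2) and a union bound. ∎

## IV. Lowering the energy of a stable solver

We now prove Theorem 2. We may take $a>0$. Suppose that a stable $A$ has $\mathbb Eh\le a$ for infinitely many $N$, and restrict to those $N$. Set

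$$\theta=\tfrac12\ln(1/a),\qquad\delta=(1-\sqrt a)^2-1/\kappa>0.$$

This choice gives

$$(1-e^{-\theta})-a(e^\theta-1)-1/\kappa=\delta. \tag{4}$$

Choose $\varepsilon\le\delta/8$ small enough that $\psi<\theta$, and let $J=\lceil4\theta/(\varepsilon\delta)\rceil$. None of these constants depends on $k$. Take $k$ large enough that $(2J+1)\varepsilon\le R/4$.

### A. Correlated formulas

All formulas below are assembled from independent uniform clauses, called *draws*. Coins independent of the draws decide which draw occupies which position.

Two formulas are *$\tau$-correlated* if, independently at each position, they contain the same draw with probability $e^{-\tau}$ and different draws otherwise. Let $\Delta(\tau)$ be the mean distance between the outputs of $A$ on such a pair. In the Efron–Stein decomposition, a component involving $r$ clauses has correlation $e^{-r\tau}$. Hence $\Delta$ is continuous and nondecreasing, with $\Delta(0)=0$. Define $\tau_1,\tau_2$ by

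$$2\tau_1+\Delta(2\tau_1)=\ell^2,\qquad2\tau_2+\Delta(2\tau_2)=R. \tag{5}$$

Start from a root formula $\Phi$. Independently for $g=1,\dots,k$, form $\Phi^g$ by keeping each root draw with probability $e^{-\tau_1}$ and redrawing the others. The anchors are $z^g=A(\Phi^g)$.

We assign draws to indices $g$ so that none is counted for two different indices. A root draw $(I,s)$ is *owned* by $g$ if $s$ is strictly closer in Hamming distance to $z^g_I$ than to every other $z^{g'}_I$. Any other draw will occur under only one index $g$, which owns it. Let $h_g$ be the energy $h$ restricted to draws owned by $g$. Then $0\le h_g\le h$.

### B. Generators

A *generator* attaches to each position $j\le m$ a packet $\eta_j$ of coins and new draws. The packets are i.i.d. and independent of the formulas above. From $\Phi^g$ and the packets, it builds a number of formulas that is bounded independently of $N$. The $j$-th clause of each is either the $j$-th clause of $\Phi^g$ or a draw from $\eta_j$, as decided by the coins in $\eta_j$.

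One of these formulas, $\Psi$, keeps the clause of $\Phi^g$ with probability $e^{-\tau_2}$. The generator returns $\Psi$ and an assignment $x$. Each $x_i$ is a fixed Boolean function of the $i$-th coordinates of the outputs of $A$ on the formulas built.

The *cost* of the generator is $\mathbb Eh_g(\Psi,x)$, and its *drift* is $\mathbb E\,d(x,A(\Psi))$. By symmetry, neither depends on $g$. The generator that returns $x=A(\Psi)$ has cost at most $a$ and drift zero.

**Lemma 3.** *Let $k$ be large in terms of $\kappa$ and $a$. For large $N$, a generator with cost at most $a$ and drift at most $J\varepsilon$ can be replaced by one whose cost is lower by at least $\varepsilon\delta/(4\theta)$ and whose drift is higher by at most $\varepsilon$.*

Applying the lemma $J$ times gives a cost of at most $a-1<0$. This contradiction proves Theorem 2, so only the lemma remains.

### C. Proof of Lemma 3

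**Building the groups.** Run the generator with packets $\eta^0$ to obtain $(\Psi^0,x^0)$. For $c=1,\dots,M$, replace each packet of $\eta^0$ by an independent copy with probability $t_c$, and run it again to obtain $(\Psi^c,x^c)$. Jointly with the root and all the $\Phi^g$, each pair has the law of $(\Psi,x)$.

Choose the deterministic numbers $t_c$ in order. The mean $\mathbb E\phi_c$ is continuous in $t_c$ and vanishes at $t_c=0$. If it takes the value $\varepsilon$, choose such a $t_c$ and label the step short. Otherwise set $t_c=1$ and label the step long; in this case $\mathbb E\phi_c<\varepsilon$. Carry out this construction for every $g$, with the same $t_c$ and independent packets.

**Their geometry.** Each Hamming distance and each $|F_c|$ in the construction is computed coordinatewise from the outputs of $A$ on boundedly many formulas. Resampling all the randomness at position $j$ redraws the $j$-th clause of each formula. The Efron–Stein inequality therefore bounds the variance of each such quantity by $O(m\,\mathbb ES^2)=o(N^2)$. So w.h.p. all the $d$ and $\phi_c$ are within $o(1)$ of their means. Fractions of shared draws also concentrate, by the law of large numbers.

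It follows that w.h.p. three properties hold.

**(P1)** *The list, with anchors $z^g$, is admissible, and $1-e^{-\phi_c}\ge\varepsilon-\varepsilon^2$ at every short step.*

Every $x^c$ and $y^c$ is within $\Delta(\tau_2)+(J+1)\varepsilon+o(1)\le3R/2$ of its anchor. Distinct anchors are at distance $\Delta(2\tau_1)+o(1)\le\ell^2+o(1)$. The bounds on $\phi_c$ follow from the choice of $t_c$.

**(P2)** *If $c$ is long, $1\le b<c$, and $\Psi^b,\Psi^c$ share a fraction $\omega_{bc}$ of their draws, then*

$$\omega_{bc}\left(e^{-d(x^c,x^b)}+e^{-d(x^c,y^b)}\right)\le2e^{-R/2}.$$

Indeed, $t_c=1$ makes the two formulas $2\tau_2$-correlated. Thus $\omega_{bc}=e^{-2\tau_2}+o(1)$, and both distances are at least $\Delta(2\tau_2)-(2J+1)\varepsilon-o(1)$. Now use (5).

**(P3)** *Let $w$ be $x^c$ or $y^c$ in group $g$. The fraction of root draws in $\Psi^c$, multiplied by the probability over $I$ that a root draw $(I,w_I)$ would not be owned by $g$, is at most $1/k$.*

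If $\tau_1\ge\ell^2/4$, the first factor is already small enough. Otherwise (5) puts the anchors at distance at least $\ell^2/2-o(1)$. Fix $g'\ne g$, and let $V$ be the Hamming distance from $w_I$ to $z^g_I$ minus that from $w_I$ to $z^{g'}_I$. Each entry of $I$ contributes $+1$ with probability at most $2R/k$, and $-1$ with probability at least $(\ell^2/2-2R)/k$. Therefore

$$\Pr(V\ge0)\le\mathbb Ee^V\le e^{2(e-1)R-(1-1/e)(\ell^2/2-2R)}\le e^{-\ell^2/4}.$$

A union bound over $g'$ gives (P3).

**A first-moment bound.** Condition on all coins, and fix any list with anchors that satisfies (P1)–(P3). For a draw $p$, let $f_{g,p}$ be the sum of the functions (3) of group $g$ over the steps $c\ge1$ whose formula contains $p$. For a possible value $C$ of this draw, put

$$f_p(C)=\sum_g\mathbf 1\{g\text{ owns }p\text{ when its value is }C\}\,f_{g,p}(C).$$

At most one term is nonzero. Since $e^t-1\ge-1$,

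$$e^{f_p}-1\le\sum_g\left[(e^{f_{g,p}}-1)+\mathbf 1\{g\text{ does not own }p,\ f_{g,p}\ne0\}\right]. \tag{6}$$

Let $C_p$ be the actual value of draw $p$, and define $Q=\sum_pf_p(C_p)/(\lambda u)$. By construction,

$$Q=\sum_g\left[(\theta-\psi)\sum_{c\text{ short}}h_g(\Psi^c,y^c)-\theta\sum_{c=1}^Mh_g(\Psi^c,x^c)\right]. \tag{7}$$

The draws are independent, so

$$\ln\mathbb Ee^{\lambda uQ}\le2^{-k}\sum_p\mathbb E_I\sum_s\left(e^{f_p(I,s)}-1\right).$$

Insert (6), apply Lemma 2 to each $f_{g,p}$, and use that every formula has $m=2^k\lambda u$ draws. By (P2), the average of $\nu_c$ over the draws of a long step is at least $1-2Me^{-R/2}=1-o_k(1)$. By (P3), the indicators in (6) contribute at most $2M\lambda u$ in total. If each group has $n_s$ short steps and $n_l$ long steps, we obtain

$$\frac{\ln\mathbb Ee^{\lambda uQ}}{k\lambda u}\le-(1-e^{-\theta})\left[n_s(\varepsilon-\varepsilon^2)+n_l\right]+o_k(1)M.$$

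Markov's inequality and Lemma 1 now show that, with probability at least $1-e^{-u}$, every list satisfying (P1)–(P3) obeys

$$\frac Qk\le\frac{M(\varepsilon+\varepsilon^2)}\kappa-(1-e^{-\theta})\left[n_s(\varepsilon-\varepsilon^2)+n_l\right]+o_k(1)M. \tag{8}$$

In particular, (8) holds w.h.p. for the list produced by the generator. Since $|Q|$ is bounded independently of $N$, it also holds in expectation. The $o_k(1)$ terms do not depend on the generator.

**The improved generator.** Let $a'\le a$ be the current cost, and put $a_c=\mathbb Eh_g(\Psi^c,y^c)$. Equations (7) and (8) give

$$\begin{aligned}(\theta-\psi)\sum_{c\text{ short}}(a'-a_c)\ge{}&n_s\left[(1-e^{-\theta})(\varepsilon-\varepsilon^2)-\psi a-\frac{\varepsilon+\varepsilon^2}\kappa\right]\\&+n_l\left[(1-e^{-\theta})-\theta a-\frac{\varepsilon+\varepsilon^2}\kappa\right]-o_k(1)M.\end{aligned}$$

By (4) and $a(e^\theta-1)\le1$, the first bracket is at least $\varepsilon(\delta-4\varepsilon)\ge\varepsilon\delta/2$. Since $\theta\le e^\theta-1$, the second is at least $\delta$. The right side is therefore at least $M\varepsilon\delta/4$ for large $k$. Hence some short step has

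$$a_c\le a'-\frac{\varepsilon\delta}{4\theta}.$$

Return $(\Psi^c,y^c)$ for this step. This is a generator: its packet at position $j$ collects the randomness used there by steps $0,\dots,c$, and $y^c$ is a coordinatewise function of $x^0,\dots,x^c$. Its cost is $a_c$, and its drift has increased by at most $\mathbb E\phi_c=\varepsilon$. ∎

## V. Exact solutions and low-degree polynomials

We prove Theorem 3 by finding the groups along a single path of formulas. Since $\kappa>1$, we can choose $\theta$ large and $\varepsilon$ small so that

$$\delta=(1-e^{-\theta})(\varepsilon-\varepsilon^2)-(\varepsilon+\varepsilon^2)/\kappa>0.$$

Set $a=\delta/(2\theta)$ and $\zeta=\varepsilon^2/8$. Suppose that $P$ succeeds with probability at least $p>0$ for infinitely many $N$. By Markov's inequality we may fix its random coefficients, at the price of replacing $p$ by $p/2$ and $\Gamma$ by $4\Gamma/p$. For each successful formula, choose one witness $x(\Phi)$.

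**A path of successes.** Let $\Phi_0,\Phi_1,\dots$ be the stationary chain that redraws each clause with probability $1-e^{-\tau}$ per step. Each monomial involves at most $D$ clauses, so the Efron–Stein decomposition gives

$$\mathbb E\|P(\Phi_0)-P(\Phi_1)\|^2\le2\tau D\Gamma N.$$

Take $\tau=p^2\varepsilon^2/(4k\Gamma D)$. Call a step *good* if both endpoints succeed and the squared change in $P$ is at most $\varepsilon^2u$. The same decomposition shows that both endpoints succeed with probability at least $p^2$. By Markov's inequality, a step is good with probability at least $p^2/2$.

We next use a positive-correlation argument of the kind introduced in [8]. Let $G$ be the transition kernel restricted to good steps. It is symmetric. For even $L$, Jensen's inequality for its spectral measure gives

$$\Pr(\text{the first }L\text{ steps are good})=\langle1,G^L1\rangle\ge\langle1,G1\rangle^L\ge(p^2/2)^L.$$

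Let $L$ be the least even integer with $\tau L\ge k[\ell^2+M(R+1)]$. Then $L=o(N)$, so this probability is $e^{-o(N)}$.

On this event, define a metric on the path indices by

$$\rho(i,i')=d(x(\Phi_i),x(\Phi_{i'}))+\tau|i-i'|.$$

Outside the two exceptional sets, a coordinate that changes between consecutive witnesses contributes at least $4$ to the squared change in $P$. Hence $\rho(i,i+1)\le2\zeta+\varepsilon^2/4+\tau\le\varepsilon^2$.

**Selecting the groups.** Start the first group at index $0$. Given $x^0,\dots,x^{c-1}$, let $x^c$ be the first subsequent witness that satisfies one of two conditions:

- its fresh variables have $\phi_c\ge\varepsilon$; or
- its $\rho$-distance from each of $x^0,\dots,x^{c-1}$ is at least $R$.

This takes at most $(R+1)/\tau$ steps. By minimality, $\phi_c\le\varepsilon+\varepsilon^2$, and $x^c$ is within $R+\varepsilon^2$ of an earlier member.

When a group is complete, start the next one at the **last** index within $\rho$-distance $\ell^2$ of a previously selected point. This index is at most $\ell^2/\tau$ steps ahead, and every later point is farther than $\ell^2$ from all earlier groups. The path is long enough to supply $k$ groups, which form an admissible list.

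**Excluding the list.** Fix indices and assignments with these geometric properties. Consider the $kM$ selected points with $c\ge1$. Let $Z_j$ count those that violate the $j$-th clause of their own formula. The $Z_j$ are independent.

Condition on a given point $x^c$ violating its $j$-th clause. This has probability $2^{-k}$ and leaves the tuple $I$ uniform. An earlier point can also violate its $j$-th clause in two ways. It can violate a different draw, which has probability at most $2^{-k}$. Or it can share the draw and agree with $x^c$ on $I$, which by (2) has probability at most $e^{-\rho}$.

Within the same group, agreement is impossible when $I$ meets $F_c$. The conditional probability that no earlier point violates its clause is therefore at least

$$\min\{1-e^{-\varepsilon},\,1-Me^{-R}\}-kM\left(e^{-\ell^2}+2^{-k}\right)\ge\varepsilon-\varepsilon^2$$

for large $k$. Summing over the first violating point gives $\Pr(Z_j\ge1)\ge kM2^{-k}(\varepsilon-\varepsilon^2)$. Since $\mathbb Ee^{-\theta Z_j}\le1-(1-e^{-\theta})\Pr(Z_j\ge1)$,

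$$\Pr\Big(\sum_jZ_j\le kMa\lambda u\Big)\le\exp\left\{-kM\lambda u\left[(1-e^{-\theta})(\varepsilon-\varepsilon^2)-\theta a\right]\right\}.$$

There are $e^{o(N)}$ choices of indices. By Lemma 1, the probability that some such list has $h\le a$ at all its points is at most

$$\exp[-kM\lambda u(\delta/2-o_k(1))]=e^{-\Omega(N)}.$$

This contradicts the lower bound $e^{-o(N)}$. ∎

## VI. Comparison with other solvers

A *sweep algorithm* stores an arbitrary state at each variable, such as the spins of several replicas, local temperatures and messages. The initial states and the update order are independent of $\Phi$. An update at $i$ may use a random seed, the clauses containing $i$, and the states of the variables in those clauses. The output $x_i$ is read from the final state at $i$.

The algorithm may also ask global yes/no questions about the formula and the current states, and use the answers in later updates. Such questions implement replica exchanges, convergence tests and the choice among stored configurations. NMC has this form once its belief propagation iterations and backbone growth rounds are counted as sweeps.

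**Corollary 4.** *Fix $\kappa>1$ and $a<h_*(\kappa)$, and let $k$ be sufficiently large. There is $c_0=c_0(k,\kappa)>0$ such that every sweep algorithm using at most $c_0\ln N$ sweeps and $\frac14\log_2N$ global questions returns $h>a$ w.h.p.*

The proof is in Appendix A. Algorithm 1 belongs to this class, so it is optimal within it up to $o_k(1)$.

The table compares our bounds with earlier ones. The first two earlier entries come from satisfying the number of clauses allowed by [5] and leaving the remainder to chance. The first row uses $\lambda=\ell+\ln\ell+1+o_k(1)$.

| Quantity | Earlier bound | This work |
|---|---|---|
| Attainable $h$ at the rigidity threshold | $(1-\gamma_*+o_k(1))/\ell$ | $(9+o_k(1))(\ln\ell/\ell)^2$ |
| Attainable $h$ at fixed $\kappa>1$ | $1-1/\kappa+o_k(1)$ | $(1-\kappa^{-1/2})^2+o_k(1)$ |
| Lower bound on $h$ for local algorithms | $k^{-2}$, for $\kappa>4.911$ [7] | $(1-\kappa^{-1/2})^2-o_k(1)$, for $\kappa>1$ |
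| Low-degree polynomials fail to solve | $\kappa>4.911$ [7, 8] | $\kappa>1$ |

## VII. Conclusions and future directions

For large $k$, the comparison of fast solvers beyond the rigidity threshold has a sharp answer at leading order. The residual energy $(1-\kappa^{-1/2})^2$ is attainable in linear time, and no stable algorithm improves on it. Within logarithmically many sweeps, any advantage from learned backbones or inhomogeneous temperatures must lie in lower-order terms.

The results have three limits. The values of $k$ required by the proofs are very large, so they neither confirm nor contradict the 4-SAT benchmarks of [1]. Corollary 4 does not cover polynomially many sweeps, which is closer to the regime of those benchmarks. Finally, Theorem 1 does not produce exact solutions. Whether a nonequilibrium dynamics can find them for some fixed $c>\gamma_*$, and in particular for $c>1$, remains open.

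## Appendix A: Stability of sweep algorithms

We prove Corollary 4. Fix the seed and the answers to all global questions. This leaves a deterministic algorithm with $T\le c_0\ln N$ sweeps. A synchronous sweep can be simulated sequentially by storing old states, so we take all sweeps to be sequential.

Redraw one clause, and call the at most $2k$ variables in its old and new versions *sources*. They are independent of the unchanged clauses. If the output at $v$ changes, then a chain of variables with increasing update times leads from a source to $v$, with consecutive variables sharing an unchanged clause. A shortest such chain repeats no variable and no clause.

The expected number of these nonrepeating chains with $L$ steps is at most

$$2k\binom{TN}{L}\left(\frac{mk^2}{N^2}\right)^L\le2k\left(\frac{e\alpha k^2T}{L}\right)^L. \tag{A1}$$

If there is none, all changes lie in the set $U$ of variables within $L$ steps of the sources.

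Any two variables of $U$ are joined to the sources by a forest of at most $2L$ clauses with at most one branch point. There are polynomially many shapes in $L$, and each clause contributes a factor bounded in terms of $k$ and $\alpha$ to the expected count. Thus $\mathbb E|U|^2\le C^L$ for some $C=C(k,\alpha)$.

Choose $L=\lceil c_1\ln N\rceil$, with $c_1>0$ small enough that $C^L\le\sqrt N/2$ for large $N$. Then choose $c_0$ so that (A1) is at most $N^{-2}$. It follows that $\mathbb ES^2\le\sqrt N$, uniformly over seeds and answers.

Fix $a<a_1<a_2<h_*(\kappa)$. Apply Theorem 2, with $a_2$, to a seed and answer string of nearly minimal expected energy for each $N$. This shows that all choices have $\mathbb Eh\ge a_1$ for large $N$.

Except with probability $N^{-\omega(1)}$, every variable occurs in at most $\ln N$ clauses. Redrawing one clause then changes the output energy $H$ by at most $1+S\ln N$. The Efron–Stein and Chebyshev inequalities give

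$$\Pr(h\le a)=O(N^{-1/2}\ln^2N).$$

For each seed there are at most $N^{1/4}$ answer strings. A union bound over these strings, followed by an average over the seed, completes the proof. ∎
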